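\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Ical}{\mathcal{I}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Ucal}{\mathcal{U}}
\newcommand{\pfrak}{\mathfrak{p}}
\newcommand{\mfrak}{\mathfrak{m}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Trd}{\operatorname{Trd}}
\newcommand{\Nrd}{\operatorname{Nrd}}

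\title{Smooth Hypersurfaces and Undecidability over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
Over any global function field we construct smooth projective hypersurfaces whose set of rational points is prescribed, uniformly in extension fields of bounded genus. We deduce that Hilbert's tenth problem over such a field is unsolvable already for smooth hypersurfaces of one fixed degree and dimension. This settles the function field case of a question of Poonen. The same construction gives, over every global function field, a smooth (hence simply connected) surface in $\PP^3$ with no rational point and with non-empty Brauer--Manin set.
\end{abstract}

\section{Introduction}

A smooth quadric over a global field has a rational point as soon as it has a point over each completion, and this can be tested by a finite computation. The same is expected of smooth hypersurfaces of dimension at least $3$ whose degree is small compared with their dimension. We show that over a global function field $K$, smooth hypersurfaces of large degree are as hard as arbitrary systems of equations. For example, there are integers $N$ and $D$ such that no algorithm, given a smooth hypersurface of degree $D$ in $\PP^N_K$, can
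\begin{enumerate}
\item decide whether it has a rational point,
\item do so under the promise that it has points everywhere locally and no Brauer--Manin obstruction,
\item bound the height of its smallest rational point, when there is one.
\end{enumerate}

Hilbert's tenth problem over $K$ asks for an algorithm that decides whether a system of polynomial equations has a solution in $K$. By work of Pheidas \cite{Phe91}, Videla \cite{Vid}, Shlapentokh \cite{Shl} and Eisentr\"ager \cite{Eis03}, there is none. These proofs give no control on the geometry of the varieties involved. Over number fields, Poonen \cite{Poo09a} reduced the general problem to the case of smooth projective geometrically integral varieties, and he asked whether it can be reduced further to smooth projective \emph{hypersurfaces}. In positive characteristic there are additional obstacles, since resolution of singularities is unavailable and a regular variety need not be smooth. The usual ways of merging several equations into one (norm forms, sums of $p$-th powers) do not help: they give a hypersurface that fails to be smooth at each of its rational points.

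A reduction to smooth hypersurfaces must produce some that violate the Hasse principle, and this is a known difficulty in itself. Varieties without rational points for which even the \'etale Brauer--Manin obstruction is absent were found by Poonen \cite{Poo10} (see Viray \cite{Vir} for characteristic $2$), and surfaces of this kind by Harpaz and Skorobogatov \cite{HS}. All of them have infinite fundamental group. Over number fields, the simply connected examples of Sarnak and Wang \cite{SW}, Poonen \cite{Poo01} and Smeets \cite{Sme} depend on conjectures of Lang or on the $abc$ conjecture. The best unconditional result we know is due to Kebekus, Pereira and Smeets \cite{KPS}, who construct simply connected \emph{fourfolds} over certain global function fields. We obtain surfaces in $\PP^3$, over every global function field.

Our construction resembles the use that Pasten, Pheidas and Vidaux \cite{PPV} make of B\"uchi's problem (see also \cite{PV}). They require the product $(x+n)(y+n)$ to be a square for many constants $n$. One such condition is harmless. Together the conditions violate a height inequality, unless $x$ and $y$ lie in one Frobenius orbit, in which case the products take the form $f\cdot f^q$ with $q$ a power of the characteristic. The resulting formula works in all function fields of bounded genus and large enough characteristic, and it leads to an encoding of arithmetic.

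Here we write down a single equation which is a sum of products $f\cdot G^q$, and show that it splits into one condition for each of many constants. A height inequality then eliminates every point except those we want to keep. Since $q$-th powers have zero differential, smoothness becomes a question of linear algebra. Finally we encode arithmetic through Frobenius orbits, as in \cite{PPV}.

We now fix the notation needed for the statements.

\begin{notation}\label{nota}
\begin{enumerate}
\item $K$ is a global function field of characteristic $p$, with field of constants $k$, and $t\in K$ is a fixed element which is not a $p$-th power. For algorithmic purposes, $K$ is given as a finite extension of $\F_p(t)$.
\item For a place $v$ of $K$, the completion is $K_v$ and the residue field is $k_v$.
\item For a projective $K$-scheme $Y$, the \emph{Brauer--Manin set} $Y(\A)^{\Br}$ consists of the $(y_v)\in\prod_vY(K_v)$ such that $\sum_v\inv_v\alpha(y_v)=0$ for all $\alpha\in\Br(Y)=H^2_{\text{\'et}}(Y,\mathbb{G}_m)$. It contains $Y(K)$.
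\item For $g\in\N$, $\Omega_g$ is the class of fields $L\supseteq K$ such that $L$ is the function field of a curve of genus at most $g$ over a perfect field, and $t$ is not a $p$-th power in $L$. If $g$ is at least the genus of $K$, then $\Omega_g$ contains $K$ and $\bar kK$.
\item For a closed subscheme $X\subseteq\PP^N_K$, $X_e$ is the locally closed set of points of $X(\bar K)$ at which the Zariski tangent space of $X_{\bar K}$ has dimension $e$.
\end{enumerate}
\end{notation}

\begin{definition}
Let $N\ge2$. A closed subscheme $X\subseteq\PP^N_K$ is \emph{admissible} if $\dim X_e+e<N$ whenever $X_e$ is not empty.
\end{definition}

This is the condition under which Kleiman and Altman \cite{KA} find a smooth hypersurface through $X$. We will use two examples:
\begin{itemize}
\item Any closed subscheme of a linear subspace $\PP^n\subset\PP^N$ is admissible if $2n<N$, because $\dim X_e\le n$ and $e\le n$.
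\item A geometrically reduced curve lying on a smooth surface is admissible if $N\ge3$, because $e\le2$ and $X_2$ is finite.
\end{itemize}

Our main tool is a Bertini theorem that adds no rational points.

\begin{theorem}\label{ThmA}
Let $X\subseteq\PP^N_K$ be admissible and let $g\in\N$. One can compute a smooth hypersurface $Y\subset\PP^N_K$ containing $X$ such that
$$
Y(L)=X(L)\qquad\text{for every }L\in\Omega_g.
$$
The degree of $Y$ depends only on $p$, on $N$, and on the number and degrees of the forms by which $X$ is given.
\end{theorem}

Applying it to a grid of conjugate lines, we get the following.

\begin{theorem}\label{ThmB}
For every $N\ge3$ there is a smooth hypersurface $Y\subset\PP^N_K$ with $Y(K)=\varnothing$ and $Y(\A)^{\Br}\neq\varnothing$.
\end{theorem}

These hypersurfaces are geometrically simply connected \cite[Exp.~XII]{SGA2}, so passing to \'etale covers yields no further obstruction. Dimension $2$ is the least possible, since a simply connected smooth projective curve is a conic.

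The next theorem answers Poonen's question over $K$.

\begin{theorem}\label{ThmC}
\begin{enumerate}
\item\label{C1} There is an algorithm that takes a system of polynomial equations over $K$ and returns a smooth projective hypersurface $Y$ with $Y(\A)^{\Br}\ne\varnothing$, such that $Y(K)\neq\varnothing$ if and only if the system has a solution in $K$.
\item\label{C2} Let $S\subseteq\N$ be recursively enumerable. There are integers $N,D$ and a computable sequence $(Y_n)_{n\in\N}$ of smooth hypersurfaces of degree $D$ in $\PP^N_K$ such that $Y_n(\A)^{\Br}\neq\varnothing$ for all $n$, and
$$
Y_n(K)\ne\varnothing\quad\text{if and only if}\quad n\in S.
$$
\end{enumerate}
\end{theorem}

\begin{corollary}\label{Cor}
There are $N$ and $D$ for which the following holds, where $\mathcal{H}$ is the set of smooth hypersurfaces of degree $D$ in $\PP^N_K$ with non-empty Brauer--Manin set.
\begin{enumerate}
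\item No algorithm decides whether a given $Y\in\mathcal{H}$ has a $K$-point.
\item No computable function of the equation of $Y$ bounds the least height of a $K$-point for all $Y\in\mathcal{H}$ that have one.
\item Any recursively enumerable set of hypersurfaces without $K$-points omits some $Y\in\mathcal{H}$ without $K$-points. Thus no obstruction whose presence can be certified by a finite computation accounts for all failures of the Hasse principle in $\mathcal{H}$.
\end{enumerate}
\end{corollary}

Besides \cite{PPV}, we rely on several earlier ideas. Sums of high powers have long been used to restrict the curves on a hypersurface, for instance by Voloch \cite{Vol}, Masuda and Noguchi \cite{MN} and Brotbek \cite{Bro}. Lemma \ref{relations} is a crude form of the stability of Frobenius direct images \cite{Sun}. The dimension count in Proposition \ref{smooth} follows \cite{KA}. The use of conjugate lines to defeat the Brauer group comes from \cite{HS}, and the use of traces of quaternions of norm one from \cite{Poo09b}.

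Here are some questions that we do not settle.

\begin{enumerate}
\item Prove Theorems \ref{ThmB} and \ref{ThmC} over number fields. A negative answer to Hilbert's tenth problem over $\Q$ has been announced \cite{OAI}, but Section \ref{SecRel} has no evident analogue there.
\item Find the least $N$ for which the first item of Corollary \ref{Cor} holds, with $D$ allowed to vary. Is it $3$?
\item Make Theorem \ref{ThmA} uniform in the characteristic, with a single equation over $\Z[t]$ for all large $p$.
\end{enumerate}

\section{Linear relations with $q$-th power coefficients}\label{SecRel}

In this section $L$ is the function field of a smooth projective curve $C$ of genus at most $g$ over an algebraically closed field $\kappa$ of characteristic $p$, and $q>1$ is a power of $p$. For a divisor $Z$ on $C$, we write $\Lcal(Z)$ for its Riemann--Roch space. The height of a non-zero vector $x\in L^n$ is
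$$
h(x)=-\sum_{v\in C(\kappa)}\min_i v(x_i),
$$
and for $\xi\in L$ we put $h(\xi)=h(1,\xi)$. We use the following standard facts.
\begin{enumerate}
\item[(H1)] $h(x)\ge0$, and $h(x)$ depends only on the projective point defined by $x$. If all $x_i$ lie in $\Lcal(Z)$, then $h(x)\le\deg Z$.
\item[(H2)] $h(x)\le h(1,x_1,\dots,x_n)\le\sum_i h(x_i)$ and $h((x_iy_j)_{i,j})=h(x)+h(y)$. Also $h(1,\xi,\dots,\xi^m)=h(\xi^m)=m\,h(\xi)$, and $h(\xi)\ge1$ if $\xi\notin\kappa$.
\item[(H3)] Let $f_0,\dots,f_r$ be forms of degree $d$, not all vanishing at $x$, and let $h(f)$ be the height of the vector of all their coefficients. Then $h(f_0(x),\dots,f_r(x))\le d\,h(x)+h(f)$.
\item[(H4)] If $\lambda\in L^{r+1}$ is non-zero and $\sum_i\lambda_i\xi^i=0$, then $h(\xi)\le h(\lambda)$. This follows from Gauss's lemma.
\end{enumerate}

The first lemma says that the relations with $q$-th power coefficients among given functions are about $q$ times smaller than the functions.

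\begin{lemma}\label{relations}
Let $w\in L^M$ be non-zero, and consider the $L$-vector space
$$
R=\Big\{a\in L^M\colon \sum_{j=1}^M a_j^qw_j=0\Big\}.
$$
There is an effective divisor $Z$ with $\deg Z\le M\left(h(w)/q+g\right)$ such that $R$ has a basis of vectors with coordinates in $\Lcal(Z)$.
\end{lemma}

\begin{proof}
Let $E=-\sum_v\min_jv(w_j)\cdot v$. Then $\deg E=h(w)$ and each $w_j$ is a section of $\Ocal_C(E)$. Let $\Phi\colon C\to C$ be the absolute $q$-th power Frobenius. The rule $a\mapsto\sum a_j^qw_j$ defines a map of $\Ocal_C$-modules
$$
\Ocal_C^M\longrightarrow\Phi_*\Ocal_C(E).
$$
Its image $\Ical$ is coherent and torsion-free, hence a vector bundle. Its generic fibre is $L^M/R$, and its rank $\rho$ satisfies $1\le\rho\le M$.

Let $E'$ be a divisor of degree $-\lfloor h(w)/q\rfloor-1$, so that $\deg(E+qE')<0$. By the projection formula,
$$
H^0(C,\Ical(E'))\subseteq H^0(C,\Ocal_C(E+qE'))=0.
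$$
The Riemann--Roch theorem gives $\deg\Ical+\rho\deg E'+\rho(1-g)\le0$. Therefore
$$
\deg\Ical\le\rho\left(\lfloor h(w)/q\rfloor+g\right)\le M\left(h(w)/q+g\right).
$$

Represent $L^M\to L^M/R$ by a $\rho\times M$ matrix, with maximal minors $\Delta_J$. These minors are sections that generate $\det\Ical$, so the vector $(\Delta_J)_J$ has height $\deg\Ical$. Fix a non-zero minor $\Delta_0$ and put
$$
Z=\sum_v\big(v(\Delta_0)-\min_Jv(\Delta_J)\big)\cdot v .
$$
This divisor is effective of degree $\deg\Ical$. By Cramer's rule, $R$ has a basis whose coordinates are $0$ or of the form $\pm\Delta_J/\Delta_0$, and these lie in $\Lcal(Z)$.
\end{proof}

The second lemma turns one equation into one condition for each constant.

\begin{lemma}\label{constants}
Let $t\in L\smallsetminus L^p$ and let $\tau=t^{1/q}$. Let $r,m\ge1$, put $M=(m+1)(r+1)$, and assume $q\ge M$. Let $u\in L^{r+1}$ be non-zero. Let $R$ be the set of vectors $\Theta=(\Theta_0,\dots,\Theta_r)$ of polynomials in $L[T]$ of degree at most $m$ such that
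$$
\sum_{i=0}^r u_i\,\Theta_i(\tau)^q=0 .
$$
There is an integer $\delta$ with
\begin{equation}\label{delta}
0\le\delta\le \frac Mq\big(h(u)+m\,h(t)\big)+Mg
\end{equation}
that has the following property. For every $\gamma\in\kappa$ there is a non-zero $\lambda\in L^{r+1}$ with $h(\lambda)\le r\delta$ and
$$
\sum_{i=0}^r\lambda_i\Theta_i(\gamma)=0\qquad\text{for all }\Theta\in R.
$$
\end{lemma}

\begin{proof}
Write $\Theta_i=\sum_ja_{ij}T^j$. The equation defining $R$ becomes $\sum_{i,j}a_{ij}^q\,u_it^j=0$. The vector $w=(u_it^j)_{i,j}\in L^M$ has height $h(u)+m\,h(t)$ by (H2). Let $Z$ be the divisor given by Lemma \ref{relations} for $w$, and put $\delta=\deg Z$. Then \eqref{delta} holds.

Take any $r+1$ elements of $R$, and let $\Delta\in L[T]$ be the determinant of the matrix having them as rows. At $T=\tau$ this matrix kills the non-zero vector $(u_i^{1/q})_i$, so $\Delta(\tau)=0$. Since $t\notin L^p$, the element $\tau$ has degree $q$ over $L$, whereas $\deg\Delta\le m(r+1)<q$. Hence $\Delta$ is the zero polynomial.

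It follows that for each $\gamma\in\kappa$ the space $R(\gamma)=\{\Theta(\gamma)\colon\Theta\in R\}$ has dimension at most $r$. It is spanned by vectors with coordinates in $\Lcal(Z)$, because $\Lcal(Z)$ is a $\kappa$-vector space. Extract a basis from these vectors and complete it to $r$ independent vectors by adding standard basis vectors. The latter also have coordinates in $\Lcal(Z)$, as $Z$ is effective. The signed $r\times r$ minors of these $r$ vectors form a non-zero vector $\lambda$ orthogonal to $R(\gamma)$. Its coordinates lie in $\Lcal(rZ)$, so $h(\lambda)\le r\delta$ by (H1).
\end{proof}

\section{Prescribing the rational points, uniformly}

In this section we prove Theorem \ref{ThmA}.

\subsection{The equation}

Let $z=(z_0,\dots,z_N)$ be the coordinates of $\PP^N$. Start from the given forms, which generate the ideal sheaf of $X$. Bring them to a common degree by multiplying by all monomials of the missing degree. Then replace each resulting form by its $N+1$ products with $z_0,\dots,z_N$. We obtain forms $f_0,\dots,f_r$ of a common degree $d\ge1$, with $r\ge1$, which still generate the ideal sheaf of $X$.

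\begin{notation}\label{choices}
We make the following choices, in this order.
\begin{enumerate}
\item The polynomials $\pi_{ab}\in\F_p[T]$, for $0\le a,b\le N$, are the first $(N+1)^2$ monic irreducible polynomials in some fixed enumeration. We put
$$
\Pi=\prod_{a,b}\pi_{ab},\qquad\Pi_{ab}=\Pi/\pi_{ab},\qquad m=\deg\Pi,\qquad M=(m+1)(r+1).
$$
\item $q$ is the least power of $p$ with $q\ge2MNdr$, and $\tau=t^{1/q}$.
\item Each coefficient $x$ of the forms $f_i$ is a root of a non-zero polynomial whose coefficients lie in $\F_p[t]$. Let $\eta_x$ bound their degrees in $t$, and let $\eta$ be the sum of the $\eta_x$ over all the coefficients.
\item $\nu=r(\eta+m+2Mg)+1$.
\item $\ell_{ab}=z_b$ if $a\ne b$, and $\ell_{aa}=t^\nu z_a$.
\item $\Ucal$ is the affine space over $K$ of tuples $U=(U_0,\dots,U_r)$ of forms of degree $r$ in $z$.
\end{enumerate}
\end{notation}

For $U\in\Ucal$ and $0\le i\le r$, define
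$$
G_i(T,z)=\Pi(T)\,U_i(z)+\sum_{a,b}\Pi_{ab}(T)\,z_a^{\,r-i}\ell_{ab}^{\,i},
$$
and let $Y_U\subseteq\PP^N$ be the zero scheme of
$$
F_U=\sum_{i=0}^rf_i(z)\,G_i(\tau,z)^q
=\sum_{i=0}^rf_i\cdot\Big(\Pi(t)\,U_i^q+\sum_{a,b}\Pi_{ab}(t)\big(z_a^{\,r-i}\ell_{ab}^{\,i}\big)^q\Big).
$$
This form has degree $d+rq$, and it has coefficients in $K$ when $U\in\Ucal(K)$. Clearly $X\subseteq Y_U$.

\subsection{Rational points}

\begin{proposition}\label{points}
For every $U\in\Ucal(K)$ and every $L\in\Omega_g$ we have $Y_U(L)=X(L)$.
\end{proposition}

\begin{proof}
We may replace the perfect constant field of $L$ by its algebraic closure $\kappa$. This does not change the genus, and $t$ does not become a $p$-th power, because the extension is separable. In particular $t\notin\kappa$, so $h(t)\ge1$. By (H4) and (H2), each coefficient $x$ of the $f_i$ has $h(x)\le\eta_xh(t)$. Hence $h(f)\le\eta\,h(t)$.

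Suppose that some non-zero $z\in L^{N+1}$ satisfies $F_U(z)=0$ and does not lie on $X$. Then $u=(f_0(z),\dots,f_r(z))$ is non-zero. Apply Lemma \ref{constants} to $u$, obtaining $R$ and $\delta$. The equation $F_U(z)=0$ says exactly that the vector $(G_i(T,z))_i$ belongs to $R$.

Fix $a$ with $z_a\neq0$. For each $b$, let $\gamma\in\kappa$ be a root of $\pi_{ab}$. At $\gamma$ the polynomial $\Pi$ vanishes, and so does every $\Pi_{a'b'}$ except $\Pi_{ab}$. Thus
$$
G_i(\gamma,z)=\Pi_{ab}(\gamma)\,z_a^r\left(\frac{\ell_{ab}(z)}{z_a}\right)^i,\qquad\text{with }\Pi_{ab}(\gamma)\,z_a^r\ne0 .
$$
By Lemma \ref{constants}, $\ell_{ab}(z)/z_a$ is a root of a non-zero polynomial whose coefficient vector has height at most $r\delta$. By (H4),
$$
h\big(\ell_{ab}(z)/z_a\big)\le r\delta\qquad\text{for all }b .
$$
The $N$ indices $b\ne a$, together with (H1) and (H2), give
\begin{equation}\label{hz}
h(z)\le Nr\delta ,
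\end{equation}
and the index $b=a$ gives
\begin{equation}\label{ht}
\nu\,h(t)\le r\delta .
\end{equation}

By (H3) and \eqref{hz} we have $h(u)\le dNr\delta+\eta\,h(t)$. Substituting in \eqref{delta} and using $q\ge2MNdr$, we find
$$
\delta\le\frac Mq\big(dNr\delta+(\eta+m)h(t)\big)+Mg\le\frac\delta2+\frac{\eta+m}2\,h(t)+Mg .
$$
Since $h(t)\ge1$, this gives $\delta\le(\eta+m+2Mg)\,h(t)$. Therefore $r\delta<\nu\,h(t)$, which contradicts \eqref{ht}.
\end{proof}

\subsection{Smoothness}

\begin{proposition}\label{smooth}
If $X$ is admissible, there is $U\in\Ucal(K)$ such that $Y_U$ is a smooth hypersurface.
\end{proposition}

\begin{proof}
We work over $\bar K$. Let $P\in\PP^N(\bar K)$, dehomogenize with respect to a coordinate that does not vanish at $P$, and let $\mfrak$ be the maximal ideal of the local ring $\Ocal_P$. Call $U$ \emph{bad at $P$} if $F_U\in\mfrak^2$. If $U$ is bad at no point, then $F_U\neq0$ and $Y_U$ is smooth.

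Let $j(P)$ be the dimension of the span of $f_0,\dots,f_r$ in $\Ocal_P/\mfrak^2$.
\begin{itemize}
\item If $P\notin X$, then among the $f_i$ are the products $z_0f,\dots,z_Nf$ for some form $f$ with $f(P)\ne0$. Hence $j(P)=N+1$.
\item If $P\in X_e$, then the $f_i$ generate the ideal of $X$ at $P$. Hence $j(P)=N-e$.
\end{itemize}

A $q$-th power is congruent modulo $\mfrak^2$ to its value at $P$, so
$$
F_U\equiv\sum_iG_i(\tau,P)^q\,f_i\pmod{\mfrak^2}.
$$
As $\bar K$ is perfect, the vectors $c\in\bar K^{r+1}$ with $\sum c_i^qf_i\in\mfrak^2$ form a linear subspace of codimension $j(P)$. The map $U\mapsto(G_i(\tau,P))_i$ is affine, and it is surjective because $\Pi(\tau)\neq0$. So the $U$ that are bad at $P$ form an affine subspace of $\Ucal$ of codimension $j(P)$.

Consider the closed set of pairs $(P,U)$ with $U$ bad at $P$. Its part over $\PP^N\smallsetminus X$ has dimension at most $N+\dim\Ucal-(N+1)$. Its part over a non-empty $X_e$ has dimension at most $\dim X_e+\dim\Ucal-(N-e)$. Both numbers are less than $\dim\Ucal$, the second one by admissibility. Hence the projection of this set to $\Ucal_{\bar K}$ is not dense. Since $K$ is infinite, $\Ucal(K)$ is dense, and some $U\in\Ucal(K)$ is bad at no point.
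\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmA}]
All the data in Notation \ref{choices} are computable. Run through $\Ucal(K)$, testing smoothness of $Y_U$ with the Jacobian criterion. By Proposition \ref{smooth} the search ends, and by Proposition \ref{points} its output has the required points. The degree $d+rq$ depends only on $p$, $N$, $d$ and $r$.
\end{proof}

\section{Case of surfaces}

In this section we prove Theorem \ref{ThmB}.

\begin{lemma}\label{poly}
There is a separable polynomial $\beta\in K[W]$ that has a root in every $K_v$ and no root in $K$.
\end{lemma}

\begin{proof}
Choose $c\in k$ with $\Tr_{k/\F_p}(c)\ne0$, and a place $v_0$ whose degree over $k$ is divisible by $p$. By the Riemann--Roch theorem there is $s\in K$ whose only pole is $v_0$, with order prime to $p$. Put
$$
\beta=(W^p-W-c)\prod_{i\in\F_p}(W^p-W-s-ic).
$$
The factors are separable and have distinct constant terms, so $\beta$ is separable. The first factor has no root in $k$, hence none in $K$. The others have none in $K$, because the poles of $W^p-W$, for $W\in K$, have order divisible by $p$.

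By Hensel's lemma, if $x$ is integral at $v$ and its residue has trace $0$ over $\F_p$, then $W^p-W-x$ has a root in $K_v$. If $\Tr_{k_v/\F_p}(c)=0$, which is the case for $v=v_0$, this applies to the first factor. Otherwise $s$ is integral at $v$, and the residue of $s+ic$ has trace $0$ for some $i\in\F_p$.
\end{proof}

\begin{notation}
\begin{enumerate}
\item $B\subset\PP^1_K$ is the finite \'etale scheme defined by $\beta$.
\item $A\subset\PP^1_K$ is the finite \'etale scheme defined by the product of an irreducible quadratic and an irreducible cubic polynomial over $k$. It consists of two closed points, of degrees $2$ and $3$.
\item $\Gamma=(A\times\PP^1)\cup(\PP^1\times B)$, viewed in $\PP^3_K$ through the Segre embedding of $\PP^1\times\PP^1$.
\end{enumerate}
\end{notation}

\begin{lemma}\label{grid}
We have $\Gamma(K)=\varnothing$. Every projective $K$-scheme $Y$ containing $\Gamma$ satisfies $Y(\A)^{\Br}\neq\varnothing$.
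\end{lemma}

\begin{proof}
The first claim holds because $A(K)$ and $B(K)$ are empty. For the second, choose $b_v\in B(K_v)$ for each $v$, and let $y_v=(0,b_v)\in\Gamma(K_v)$. Let $\alpha\in\Br(Y)$ and put $\iota_v=\inv_v\alpha(y_v)$. Recall that $\Br(\PP^1_F)=\Br(F)$ for every field $F$ (see \cite{CTS}). So the pull-back of $\alpha$ to the line $\PP^1\times\{b_v\}$ over $K_v$ is the constant class $\alpha(y_v)$.

Let $a$ be a closed point of $A$, with residue field $K'$ of degree $n\in\{2,3\}$. The pull-back of $\alpha$ to the line $\{a\}\times\PP^1$ is a constant class $\alpha'\in\Br(K')$. If $w$ is a place of $K'$ above $v$, the two lines meet at the $K'_w$-point $(a,b_v)$. Evaluating $\alpha$ there gives
$$
\inv_w\alpha'=[K'_w:K_v]\,\iota_v,\qquad\text{hence}\qquad\sum_{w\mid v}\inv_w\alpha'=n\,\iota_v .
$$
Since this holds for both $n=2$ and $n=3$, we have $\iota_v=0$ for almost all $v$. The reciprocity law over $K'$ gives $n\sum_v\iota_v=0$ for both values of $n$. Therefore $\sum_v\iota_v=0$, and $(y_v)\in Y(\A)^{\Br}$.
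\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmB}]
The curve $\Gamma$ is geometrically reduced and lies on a smooth quadric surface, so it is admissible in $\PP^N$ for $N\ge3$. Theorem \ref{ThmA}, with $g$ the genus of $K$, gives a smooth hypersurface $Y\supset\Gamma$ with $Y(K)=\Gamma(K)$. We conclude by Lemma \ref{grid}.
\end{proof}

\section{Encoding of the natural numbers}

In this section we prove Theorem \ref{ThmC} and Corollary \ref{Cor}.

\subsection{From affine to projective equations}

Fix four distinct places $v_1,\dots,v_4$ of $K$. Let $\HH$ be the quaternion algebra over $K$ ramified exactly at $v_1,v_2$, and $\HH'$ the one ramified exactly at $v_3,v_4$. Let $Q\subset\PP(\HH\oplus K)=\PP^4$ be the quadric $\Nrd(y)=w^2$. Since $\HH$ is a division algebra, every $K$-point $(y:w)$ of $Q$ has $w\ne0$. So we have a map
$$
\sigma\colon Q(K)\to K,\qquad(y:w)\mapsto\Trd(y)/w .
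$$
Define $Q'$, with coordinates $(y':w')$, and $\sigma'$ in the same way from $\HH'$.

\begin{lemma}\label{traces}
Every element of $K$ is of the form $\sigma(P)+\sigma'(P')$ with $P\in Q(K)$ and $P'\in Q'(K)$.
\end{lemma}

\begin{proof}
Let $v$ be a place. In the quadratic extension of $k_v$, the elements of norm $1$ form a group of order $|k_v|+1$, which is not contained in $k_v$. So there is $c_v\in k_v$ such that $W^2-c_vW+1$ is irreducible over $k_v$.

Suppose that $x\in K$ is integral with residue $c_v$ at $v=v_1,v_2$. Then $W^2-xW+1$ defines a separable quadratic extension of $K$ in which neither $v_1$ nor $v_2$ splits. By the Albert--Brauer--Hasse--Noether theorem this extension embeds in $\HH$. The image of $W$ has reduced norm $1$ and reduced trace $x$, so $x\in\sigma(Q(K))$. The same holds for $\HH'$ and $v_3,v_4$.

Given $\xi\in K$, weak approximation provides $x\in K$ such that $x$ has residue $c_v$ at $v_1,v_2$ and $\xi-x$ has residue $c_v$ at $v_3,v_4$.
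\end{proof}

\begin{lemma}\label{projective}
From a system of $l\ge1$ polynomial equations over $K$ of degree at most $e$ in $s\ge1$ unknowns, one can compute a closed subscheme $X'\subseteq\PP^n_K$, with $n\ge3$, that has a $K$-point if and only if the system has a solution in $K$. The integer $n$, and the number and degrees of the forms defining $X'$, depend only on $l$, $e$ and $s$.
\end{lemma}

\begin{proof}
Work in $(Q\times Q')^s$. In each equation, substitute $\Trd(y_j)/w_j+\Trd(y'_j)/w'_j$ for the $j$-th unknown, and multiply by $\prod_j(w_jw'_j)^e$. The result is homogeneous of degree $e$ in each of the $2s$ groups of coordinates. It is therefore a form of degree $e$ in the coordinates of the Segre embedding of $(\PP^4)^{2s}$. Let $X'$ be defined by these forms together with fixed equations for $(Q\times Q')^s$.

No $w_j$ or $w'_j$ vanishes at a $K$-point, so each point of $X'(K)$ gives a solution of the system. By Lemma \ref{traces}, every solution arises in this way.
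\end{proof}

\begin{proof}[Proof of Item \ref{C1} of Theorem \ref{ThmC}]
Let $X'\subseteq\PP^n$ be given by Lemma \ref{projective}, and place $\Gamma$ in a coordinate subspace $\PP^3\subseteq\PP^n$. Let $X\subseteq\PP^n$ be defined by the products of the equations of $X'$ with those of $\Gamma$. Then $X\supseteq\Gamma$, and $X(K)=X'(K)$ by Lemma \ref{grid}. View $\PP^n$ as a coordinate subspace of $\PP^N$ with $N=2n+1$, so that $X$ is admissible.

Theorem \ref{ThmA}, with $g$ the genus of $K$, computes a smooth hypersurface $Y\supset X$ with $Y(K)=X'(K)$. By Lemma \ref{grid}, $Y(\A)^{\Br}\ne\varnothing$. Note that $N$ and the degree of $Y$ depend only on $K$, $l$, $e$ and $s$.
\end{proof}

\subsection{Frobenius orbits and the end of the proof}

A subset of $K^m$ is \emph{Diophantine} if it is a projection of the solution set in $K$ of a system of polynomial equations over $K$. Diophantine sets are closed under finite unions, finite intersections and projections. For $a,b\in\N$, write $a\mid_pb$ if $b=p^ja$ for some $j\in\Z$. Fix a place $\pfrak$ of $K$, with valuation ring $\Ocal_\pfrak$ and uniformizer $\varpi$. We need the following known results.

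\begin{theorem}\label{known}
\begin{enumerate}
\item The set $\{(x,x^{p^j})\colon x\in K,\ j\in\N\}$ is Diophantine over $K$.
\item The ring $\Ocal_\pfrak$ is Diophantine over $K$.
\item Multiplication is positive existentially definable in $(\N;0,1,+,\mid_p)$.
\item Every recursively enumerable subset of $\N$ is positive existentially definable in $(\N;0,1,+,\cdot)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Item 1 is obtained in \cite{PPV} from B\"uchi's problem when $p$ is large with respect to the genus, and in \cite{ES} for all function fields of positive characteristic. For Item 2 see \cite{Eis05}. Item 3 is from \cite{Phe87}, and \cite{PPV} gives a formula independent of $p$. Item 4 is the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Mat}.
\end{proof}

\begin{lemma}\label{family}
Let $S\subseteq\N$ be recursively enumerable. There is a system $\Sigma(a,x_1,\dots,x_s)$ of polynomial equations over $K$ such that, for each $n\in\N$, the system $\Sigma(\varpi^n,x_1,\dots,x_s)$ has a solution in $K$ if and only if $n\in S$.
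\end{lemma}

\begin{proof}
We use the encoding of \cite{PPV}. The set $V=\Ocal_\pfrak\smallsetminus\{0\}$ is Diophantine, and $\ord_\pfrak$ maps it onto $\N$. For $x,y,y'\in V$ we have:
\begin{itemize}
\item $\ord_\pfrak x=\ord_\pfrak y$ if and only if $x/y$ and $y/x$ lie in $\Ocal_\pfrak$;
\item $\ord_\pfrak x+\ord_\pfrak y=\ord_\pfrak y'$ if and only if $xy$ and $y'$ have the same order;
\item $\ord_\pfrak x\mid_p\ord_\pfrak y$ if and only if one of $x,y$ has the same order as a $p^j$-th power of the other, for some $j\in\N$.
\end{itemize}
By Items 1 and 2 of Theorem \ref{known} these conditions are Diophantine. The constants $0$ and $1$ are the orders of $1$ and $\varpi$. Hence the preimage in $V$ of any set that is positive existentially definable in $(\N;0,1,+,\mid_p)$ is Diophantine. By Items 3 and 4, $S$ is such a set.
\end{proof}

\begin{proof}[Proof of Item \ref{C2} of Theorem \ref{ThmC}]
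Let $Y_n$ be the output of the algorithm of Item \ref{C1} on the system $\Sigma(\varpi^n,x_1,\dots,x_s)$ of Lemma \ref{family}. The numbers $l$, $e$ and $s$ can be taken independent of $n$. Hence all the $Y_n$ lie in the same projective space and have the same degree.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
Apply Item \ref{C2} of Theorem \ref{ThmC} to a set $S$ that is recursively enumerable and not recursive. All the $Y_n$ lie in $\mathcal{H}$.
\begin{enumerate}
\item Such an algorithm would decide $S$.
\item The points of $\PP^N(K)$ of bounded height form a finite set that can be listed, so a computable bound would give an algorithm as in the first item.
\item Otherwise the complement of $S$ would be recursively enumerable.\qedhere
\end{enumerate}
\end{proof}

\end{document}
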